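\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{conv}[subsubsection]{Convention}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bbA}{\mathbb A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Tsen's theorem on open Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

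\begin{abstract}
We prove that the field of meromorphic functions on a non-compact Riemann surface is $C_1$. More generally, every smooth projective rationally connected variety over this field has a rational point, and its jets can be prescribed along any closed discrete set. The proof extends a section one disc at a time, by smoothing combs and gluing along circular arcs.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Rational points in the compact case}
A field is $C_1$ if every form of degree $d\ge1$ in more than $d$ variables has a nontrivial zero over it. By Tsen's theorem, the meromorphic functions on a compact Riemann surface form a $C_1$ field; see \cite{Lang}. Graber, Harris and Starr \cite{GHS} proved that every smooth projective rationally connected variety over such a field has a rational point.

Both proofs work in finite-dimensional parameter spaces. Tsen counts the coefficients of a solution with bounded poles. Graber, Harris and Starr degenerate a multisection inside a proper moduli space of stable maps.

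\subsection{Open Riemann surfaces}
Let $S$ be a non-compact Riemann surface, such as the plane or the disc, and let $\cM(S)$ be its field of meromorphic functions. A variety over $\cM(S)$ is a holomorphic family of complex varieties. The family need not be algebraic, and it may have infinitely many singular fibers.

M.~Artin showed that the Brauer group of $\cM(S)$ vanishes, so that this field has cohomological dimension one; see \cite{Guralnick}. Benoist \cite{Benoist} has developed the corresponding cohomological theory for Stein surfaces. Cohomological dimension one is a consequence of the $C_1$ property but does not imply it. To our knowledge it has remained open whether $\cM(S)$ is $C_1$, even for $S=\CC$, and whether the theorem of Graber, Harris and Starr holds over it. We answer both questions affirmatively.

Solving the equations over each relatively compact part of $S$ is not enough, since the solutions need not converge. One needs a Runge theorem for the solutions, valid in the presence of singular fibers.

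\subsection{The gluing method}
Suppose that we have a section $t$ near a compact set $K$ and a section $s$ near a small disc $D$. We look for a section near $K\cup D$ which is close to $t$ away from the disc.

After a small perturbation, $t$ is algebraic over $\cM(S)$. Join $s$ to $t$ by a very free rational curve. This curve is defined only over a finite extension, so we attach all its conjugates to a constant curve at $s$. The result is a comb defined over the disc. Smoothing such combs is Koll\'ar's method for producing rational curves over local fields \cite{Kollar-local}.

Now separate $K$ from $D$ along circular arcs. Arcs of general radius avoid the branch points of the finite extension. Along them the tooth through $t$ is single valued, and so is the coordinate $\theta$ of the point where it is attached. We then solve two nonlinear Cousin problems.
\begin{itemize}
\item[Step 1] Smooth the comb and perturb $t$, so as to obtain a family $f$ of rational curves over the disc with $f(\theta)=t$ near the arcs.
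\item[Step 2] Approximate $\theta$ near the arcs by a polynomial $\theta_1$, and perturb $f$ and $t$ so that $f(\theta_1)=t$ there.
\end{itemize}
The section $f(\theta_1)$ is defined on the whole disc, and it extends the perturbed $t$. The polynomial $\theta_1$ may be very large away from the arcs. This does no harm, because $f$ is defined on all of $\PP^1$.

\subsection{The main theorem}

\begin{theorem}\label{T:main}
Let $S$ be a connected non-compact Riemann surface, and let $X\subset\PP^N$ be a smooth projective rationally connected variety over $\cM=\cM(S)$. Then $X(\cM)\neq\emptyset$.

More precisely, for any data $K,t,\Lambda,t_\lambda,m_\lambda$ as in \ref{guide} and any $\eps>0$, there is $x\in X(\cM)$ such that
\[
\dist(x(z),t(z))<\eps\quad(z\in K),\qquad
j^{m_\lambda}_\lambda x=j^{m_\lambda}_\lambda t_\lambda\quad(\lambda\in\Lambda).
\]
\end{theorem}

\subsubsection{Guide to the statement}\label{guide}
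\begin{enumerate}
\item Choose homogeneous equations for $X$ with coefficients holomorphic on $S$. A \emph{section} over an open set $W\subset S$ is a holomorphic map $W\to\PP^N(\CC)$ satisfying these equations. For connected $W$ this is the same as a point of $X(\cM(W))$.
\item Distances are taken in the Fubini--Study metric, and $j^m_\lambda$ is the $m$-jet at $\lambda$ of a map to $\PP^N(\CC)$.
\item $K\subset S$ is a compact \emph{Runge} set, possibly empty. This means that no component of $S\smallsetminus K$ is relatively compact.
\item $t$ is a section over a neighborhood of $K$.
\item $\Lambda\subset S$ is closed and discrete, possibly infinite. It may contain points over which the fiber is singular.
\item For $\lambda\in\Lambda$, the integer $m_\lambda\ge0$ is arbitrary, and $t_\lambda$ is a point of $X$ over the completion $\widehat\cM_\lambda\simeq\CC((\zeta))$. If $\lambda\in K$, we require $t_\lambda$ to be the germ of $t$.
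\end{enumerate}

\begin{corollary}\label{C:C1}
The field $\cM(S)$ is $C_1$. More generally, let $F_1,\dots,F_l$ be forms in $N+1$ variables with coefficients holomorphic on $S$, of positive degrees $d_i$ with $\sum d_i\le N$. Then there are holomorphic functions $a_0,\dots,a_N$ on $S$, without common zeros, such that $F_i(a_0,\dots,a_N)=0$ for all $i$.
\end{corollary}

Lang \cite{Lang-real} conjectured that the function field of a real algebraic curve without real points is $C_1$. Our argument also proves the counterpart of this statement for open surfaces.

\begin{theorem}\label{T:real}
Let $S$ be as above, with an antiholomorphic involution $\iota$ which has no fixed points. Let $\cM^\iota$ be the field of meromorphic functions satisfying $a(\iota z)=\overline{a(z)}$. Then every smooth projective rationally connected variety over $\cM^\iota$ has a rational point, and $\cM^\iota$ is $C_1$.
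\end{theorem}

\subsection{The algebraic approach}
Over a compact base, prescribing finitely many jets of a section is the problem of weak approximation. Hassett and Tschinkel \cite{HT} solved it at places of good reduction and conjectured it at all places. Benoist and Wittenberg \cite{BW} added uniform approximation on compact sets in their notion of tight approximation. The second part of Theorem \ref{T:main} is modeled on these properties. Both concern algebraic families, whereas our families are arbitrary holomorphic ones and the number of prescribed jets may be infinite.

\subsection{The Oka-theoretic approach}
Holomorphic maps from open Riemann surfaces to a fixed rationally connected manifold are studied in \cite{CW,AF}; see also Gournay's Runge theorem \cite{Gournay}. These are sections of a constant family, for which existence is not an issue.

From Oka theory we take Gromov's sprays and the method of gluing them by an implicit function theorem \cite{Gromov,Forstneric}. Field patching \cite{HHK} is an algebraic relative of this method. The sprays we need are local in the parameter, and they exist on every smooth variety. Rational connectedness is used only to obtain local sections and to construct the comb.

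\subsection{Outline of the paper}
Section \ref{S:sprays} constructs sprays and shows that sections can be approximated by algebraic ones. Section \ref{S:seams} proves the gluing statement, and Section \ref{S:combs} constructs the combs. In Section \ref{S:extension} we extend a section over one disc. The theorems above are deduced in Section \ref{S:global}. Appendix \ref{A} states the results that we quote.

\subsection{Conventions}
The surface $S$ and the variety $X$ of Theorem \ref{T:main} are fixed throughout. Rationally connected varieties are geometrically integral, and rational connectedness is understood over an algebraic closure. We assume $n=\dim X>0$, the other case being trivial.

A \emph{domain} is a nonempty connected open subset of $S$. A \emph{discrete} subset of a domain is always closed in that domain. Polydiscs are open and centered at the origin. On a disconnected open set, all constructions are made component by component.

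\subsection{Notation}\ \par\medskip
\noindent
\begin{tabular}{ll}
$\cO(V)$, $\cM(V)$ & holomorphic and meromorphic functions on $V$\\
$H^\infty(V)$ & bounded holomorphic functions, with the supremum norm\\
$X_z$ & the complex fiber of $X$ over a general point $z\in S$\\
$\zeta$ & coordinate on a disc in $S$\\
$A_r$, $B_r$, $C_r$ & the two pieces to be glued, and their intersection\\
$u,v,w$ & parameters of sprays\\
$\eta$, $\theta$ & smoothing parameter of a comb, position of a tooth
\end{tabular}

\section{Sprays and charts}\label{S:sprays}

\subsection{General fibers}\label{SS:spread}
Let $V$ be a domain. By \ref{A:functions}(1), the field $\cM(V)$ is the filtered union of the rings $\cO(V)[1/k]$ with $k\ne0$. Hence any finite collection of varieties and morphisms over $\cM(V)$ is defined over one of these rings. We can arrange that smooth morphisms remain smooth, that \'etale morphisms remain \'etale, and that finitely many given matrices keep their rank \cite[\S\S8, 17.7]{EGA}. Evaluating at $z$ gives complex varieties and morphisms with the same properties, for all $z$ outside a discrete set. In particular $X_z\subset\PP^N(\CC)$ is smooth of dimension $n$ for such $z$.

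\subsection{Sprays}
For a polydisc $P\subset\CC^d$ with coordinates $u$, put
\[
R(V,P)=\cO(V\times P)\otimes_{\cO(V)}\cM(V).
\]
Thus we allow denominators which depend only on $z\in V$.

\begin{definition}
Let $Y$ be a smooth variety over $\cM(V)$ and let $y\in Y(\cM(V))$. A \emph{spray through $y$} is a point $\sigma\in Y(R(V,P))$ whose restriction to $u=0$ is $y$. It is \emph{dominating} if its derivative $\cM(V)^d\to T_yY$ at $u=0$ is surjective.
\end{definition}

Let $V'\subset V$ be a domain and let $u:V'\to P$ be holomorphic. Substitution defines a homomorphism $R(V,P)\to\cM(V')$, and hence a point $\sigma(u)\in Y(\cM(V'))$.

\begin{lemma}\label{L:spray}
Let $Y$ be a smooth affine variety of dimension $d$ over $\cM(V)$, with a rational point $y$. Let $x_1,\dots,x_d$ be regular functions which vanish at $y$ and have independent differentials there. Fix further regular functions $g_1,\dots,g_l$, a nonzero $h_0\in\cO(V)$, and a domain $V_0\Subset V$.

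Then there are a nonzero $h\in\cO(V)$ and a spray $\sigma\in Y(R(V_0,P))$ through $y$ such that
\[
x_i(\sigma)=hu_i,\qquad g_j(\sigma)-g_j(y)\in h_0\,\cO(V_0\times P).
\]
In particular $\sigma$ is dominating.
\end{lemma}

\begin{proof}
Complete the $x_i$ to generators $x_1,\dots,x_e$ of the coordinate ring, with $x_j$ in the square of the maximal ideal of $y$ for $j>d$. This embeds $Y$ in $\bbA^e$ with $y$ at the origin. On $Y$ we have equations
\[
x_j=Q_j(x_1,\dots,x_e),\qquad d<j\le e,
\]
where the polynomials $Q_j$ have no terms of degree less than two. The scheme defined by these equations contains $Y$ and is smooth of dimension $d$ at the origin. It therefore coincides with $Y$ on an open set $\{g\neq0\}$, where $g$ is a polynomial with $g(0)=1$.

Write the $g_j$ as polynomials. Let $h_1\in\cO(V)$ be a common denominator for the coefficients of $g$, the $g_j$ and the $Q_j$. Put $h=h_0h_1$ and substitute $x=hu$. The equations become
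\[
u_j=h^{-1}Q_j(hu_1,\dots,hu_e),\qquad d<j\le e.
\]
The right hand sides have holomorphic coefficients and vanish to order two at $u=0$. Since $\overline V_0$ is compact, the implicit function theorem solves for $u_{d+1},\dots,u_e$ as holomorphic functions on some $V_0\times P$, vanishing on $V_0\times\{0\}$.

The polynomials $g(hu)-1$ and $g_j(hu)-g_j(0)$ have coefficients in $h_0\cO(V)$ and no constant term. After shrinking $P$, the function $g(hu)$ is a unit. The solution is then a point of $Y$ with the stated properties.
\end{proof}

\begin{remark}\label{R:adic}
Let $\lambda\in V_0$, and let $\cN$ be a neighborhood of $y$ in $Y(\widehat\cM_\lambda)$ for the valuation topology. Take the $g_j$ to generate the coordinate ring, and take $h_0$ vanishing to high order at $\lambda$. Then $\sigma(u)\in\cN$ for every holomorphic $P$-valued map $u$ defined near $\lambda$.
\end{remark}

\subsection{Charts along a section}

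\begin{lemma}\label{L:chart}
Let $t$ be a section near a compact set $K$, let $\Lambda_0\subset K$ be finite, and let $m\geq0$. There are a neighborhood $W$ of $K$ with finitely many components, a polydisc $P_0\subset\CC^n$, and a uniformly continuous holomorphic map $\beta:W\times P_0\to\PP^N(\CC)$ with the following properties.
\begin{enumerate}
\item $\beta(z,0)=t(z)$.
\item For $W'\subset W$ open and $v:W'\to P_0$ holomorphic, the map $z\mapsto\beta(z,v(z))$ is a section. It has the same $m$-jets as $t$ at the points of $\Lambda_0\cap W'$.
\item For $z$ outside a discrete set, $\beta(z,\cdot):P_0\to X_z$ is locally biholomorphic at $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only finitely many components of the domain of $t$ meet $K$, and we treat each such component $V$ separately. Write $t=[a_0:\dots:a_N]$, where the $a_j\in\cO(V)$ have no common zero and, say, $a_0\neq0$. Let $X_0,\dots,X_N$ be the homogeneous coordinates.

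Choose an affine open subset $X^\circ\subset X\cap\{X_0\ne0\}$ containing the image of $t$, together with an \'etale map $\xi:X^\circ\to\bbA^n$, both defined over $\cM$. Apply Lemma \ref{L:spray} to $X^\circ_{\cM(V)}$ with
\[
x_i=\xi_i-\xi_i(t),\qquad g_j=a_0X_j/X_0.
\]
Take $V_0\supset K\cap V$, and take $h_0$ vanishing to order $m+1$ on $\Lambda_0\cap V$. Set
\[
\beta=[a_0:g_1(\sigma):\dots:g_N(\sigma)].
\]
The entries are holomorphic. They are congruent to the $a_j$ modulo $h_0$, and equal to them at the parameter $0$. Pass to a relatively compact subdomain of $V_0$ containing $K\cap V$, and to a smaller polydisc. Then the entries have no common zero, and $\beta$ is uniformly continuous. This gives (1) and (2). Property (3) follows from \ref{SS:spread}, because $\xi_i(\beta)=\xi_i(t)+hv_i$.
\end{proof}

\subsection{Algebraic sections}
We call a section over $W$ \emph{algebraic} if, for each component $W_i$, the morphism $\Spec\cM(W_i)\to X$ factors through a closed point of $X$. Thus the word refers to algebraicity over $\cM$.

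\begin{lemma}\label{L:algebraic}
A section near a compact set $K$ can be approximated uniformly on $K$ by algebraic sections near $K$, keeping finitely many jets at points of $K$ fixed.
\end{lemma}

\begin{proof}
We use the notation of the preceding proof and work on one component of $W$. Let $L$ be a compact connected neighborhood, inside this component, of the corresponding part of $K$. It suffices to find $v_1,\dots,v_n$, holomorphic near $L$ and arbitrarily small on $L$, such that
\[
\xi_i(t)+hv_i\in\cM.
\]
Indeed, $\beta(z,v(z))$ then lies in the fiber of $\xi$ over an $\cM$-point, and this fiber is finite.

Put $a=\xi_i(t)$. By \ref{A:functions}(1) there is $b_0\in\cM$ such that $(a-b_0)/h$ is holomorphic near $L$. There is also $k\in\cO(S)$ such that $k/h$ is a unit near $L$. By \ref{A:functions}(2) we can approximate $(a-b_0)/k$ on $L$ by a function $c\in\cM$ without poles on $L$. Put $b=b_0+kc\in\cM$. Then
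\[
v_i=\frac{b-a}{h}=\frac kh\Bigl(c-\frac{a-b_0}{k}\Bigr)
\]
is as required.
\end{proof}

\section{Seams and gluing}\label{S:seams}

\subsection{Seams}

\begin{conv}\label{C:setup}
In this section and in Section \ref{S:extension} we fix the following.
\begin{enumerate}
\item A coordinate disc $V=\{|\zeta|<2\}\Subset S$ with center $p$. We put $D=\{|\zeta|\le1\}$.
\item A compact set $K\subset S$ which contains none of the circles $\{|\zeta|=r\}$ with $1<r<2$. It need not be Runge.
\item A finite set $\Lambda_0\subset K\smallsetminus V$, an integer $m\ge0$, and $\eps>0$.
\end{enumerate}
Two sections near $K\smallsetminus V$ are \emph{$\eps$-close} if their distance is less than $\eps$ on $K\smallsetminus V$ and they have the same $m$-jets on $\Lambda_0$.
\end{conv}

For $1<r<2$ put
\[
A_r=K\smallsetminus\{|\zeta|<r\},\qquad B_r=\{|\zeta|\le r\},\qquad C_r=A_r\cap B_r.
\]
Then $A_r\cup B_r\supset K\cup D$. We call $C_r$ the \emph{seam}. It is a proper closed subset of a circle.

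Consequently $C_r$ has arbitrarily small compact neighborhoods $L\subset V\smallsetminus\{p\}$ which are finite disjoint unions of closed annular sectors, each of angle less than $2\pi$. We call these \emph{sector neighborhoods}. The components of the interior of $L$ are simply connected. The complement of $L$ in the $\zeta$-plane is connected, so functions holomorphic near $L$ are uniform limits on $L$ of polynomials in $\zeta$.

\subsubsection{Moving the seam}\label{move}
Open sets containing $A_r$, $B_r$ and $C_r$ also contain $A_{r'}$, $B_{r'}$ and $C_{r'}$ respectively when $r'$ is close to $r$. A discrete subset of a neighborhood of $C_r$ is countable, so it meets only countably many circles. Thus an arbitrarily small change of $r$ makes the seam avoid such a subset, while all sections and sprays chosen so far remain defined near the relevant pieces. We refer to this as \emph{moving the seam}, and we keep the letter $r$ for the new radius.

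\subsection{The additive problem}
We use the following standard form of Cousin's problem with bounds.

\begin{lemma}\label{L:cousin}
Let $A_1,B_1\subset S$ be open, and let $\Omega\Subset A_1\cup B_1$ be open. Put $A'=\Omega\cap A_1$, $B'=\Omega\cap B_1$ and $C'=A'\cap B'$. There are bounded linear maps
\[
a:H^\infty(C')\to H^\infty(A'),\qquad b:H^\infty(C')\to H^\infty(B')
\]
such that $a(c)+b(c)=c$ on $C'$.
\end{lemma}

\begin{proof}
The compact sets $\overline\Omega\smallsetminus B_1$ and $\overline\Omega\smallsetminus A_1$ are disjoint. Choose a smooth function $\chi$ on $S$ which is $0$ near the first and $1$ near the second. Extension by zero makes $\chi c$ a smooth function on $A'$, and $(1-\chi)c$ a smooth function on $B'$. It also makes $c\,\bar\partial\chi$ a bounded smooth form on $\Omega$.

Solve $\bar\partial g=c\,\bar\partial\chi$ using the bounded linear operator of \ref{A:functions}(3). Then $a(c)=\chi c-g$ and $b(c)=(1-\chi)c+g$ are as required.
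\end{proof}

\subsection{Gluing a spray to a section}
In the next statement the spray is given only near the seam. The parameter $u$ in the conclusion is defined on a whole disc.

\begin{proposition}\label{P:glue}
Let $t$ be a section near $A_r$, and let $B_1\subset V$ be an open neighborhood of $B_r$. Let $U$ be a neighborhood of $C_r$ on which $t$ is defined. Let $\tau$ be a spray through $t|_U$ with parameters $(u,w)\in P\times P'\subset\CC^d\times\CC$, and assume that $\tau|_{w=0}$ is dominating.

Then, after moving the seam, there are
\begin{itemize}
\item a sector neighborhood $L\subset U$ of $C_r$,
\item an open set $A'\supset A_r$ and an open disc $B'$ with $B_r\subset B'\subset B_1$ and $A'\cap B'\subset L$,
\item a number $\delta>0$,
\end{itemize}
with the following property. For every function $w$, holomorphic near $L$ and with $|w|<\delta$ on $L$, there are a holomorphic map $u:B'\to P$ and a section $t'$ over $A'$, $\eps$-close to $t$, such that
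\[
\tau(u,w)=t'\qquad\text{on }A'\cap B'.
\]
\end{proposition}

\begin{proof}
Let $\beta:W\times P_0\to\PP^N(\CC)$ be given by Lemma \ref{L:chart} for $t$, $A_r$, $\Lambda_0$ and $m$. We may assume that $U\subset W$ and that $U$ has finitely many components.

By \ref{SS:spread}, outside a discrete subset of $U$ the spray $\tau$ is a holomorphic map. It satisfies $\tau(z,u,w)\in X_z$, and it is submersive in $u$ at $(u,w)=0$. Move the seam off this set and off the set in Lemma \ref{L:chart}(3), and shrink $U$ and $P\times P'$. Inverting $\beta$ in the fibers, we obtain a holomorphic map $\gamma:U\times P\times P'\to P_0$ with
\[
\tau(z,u,w)=\beta(z,\gamma(z,u,w)),\qquad\gamma(z,0,0)=0.
\]
The matrix $G(z)=\partial_u\gamma(z,0,0)$ is surjective for every $z\in U$.

Choose a sector neighborhood $L\subset U$ of $C_r$. Choose an open set $A_1$ with $A_r\subset A_1\subset W$, and shrink it and $B_1$ until $A_1\cap B_1\subset L$. Apply Lemma \ref{L:cousin} with a neighborhood $\Omega\Subset A_1\cup B_1$ of $A_r\cup B_r$. This gives $A',B',C'$ and operators $a,b$, which we apply to vectors componentwise.

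By \ref{A:functions}(1), $G$ has a holomorphic right inverse on $U$. Approximate this inverse on $L$ by a matrix $Q$ of polynomials in $\zeta$, closely enough that
\[
\|b\|\cdot\sup_L\|GQ-I\|<1.
\]
Consider the map
\[
\Phi(c,w)=a(c)+\gamma\bigl(z,Q\,b(c),w\bigr)
\]
from a neighborhood of the origin in $H^\infty(C')^n\times H^\infty(C')$ to $H^\infty(C')^n$. It is continuously differentiable, because $\gamma$ is holomorphic near the compact set $L\times\{0\}$. We have $\Phi(0,0)=0$. The derivative in $c$ at the origin is
\[
c\longmapsto a(c)+GQ\,b(c)=c+(GQ-I)\,b(c),
\]
which is invertible.

By the implicit function theorem in Banach spaces, for all small $w$ there is a solution $c$ of $\Phi(c,w)=0$, and $c\to0$ as $w\to0$. Put $u=Q\,b(c)$ on $B'$ and $v=-a(c)$ on $A'$. Then $v=\gamma(z,u,w)$ on $C'$. If $\delta$ is small, $u$ takes values in $P$ and $v$ takes values in $P_0$. Moreover the section $t'(z)=\beta(z,v(z))$ is $\eps$-close to $t$, and it equals $\tau(u,w)$ on $C'$. Finally, replace $B'$ by a smaller open disc containing $B_r$.
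\end{proof}

\section{Combs and their smoothings}\label{S:combs}

This section is algebraic. The construction is that of \cite{Kollar-local}; we also keep track of one point on each tooth.

\begin{conv}
We fix a field extension $F$ of $\cM$, a point $s\in X(F)$, and a nonempty finite reduced subscheme $Z\subset X_F$.
\end{conv}

\subsection{The teeth}\label{SS:teeth}
By \ref{A:rc}(1), each point of $Z$ is joined to $s$ by a very free rational curve defined over a finite extension of its residue field. Taking the disjoint union, we obtain a finite \'etale $F$-scheme $T$ and a morphism
\[
\phi:\PP^1\times T\to X_F
\]
with the following properties:
\begin{enumerate}
\item $\phi$ is very free on every geometric component;
\item $\phi(\infty,\cdot)$ is constant with value $s$;
\item $\phi(0,\cdot)$ maps $T$ onto $Z$.
\end{enumerate}
As $F$ is infinite, we can embed $T$ in $\bbA^1_F\smallsetminus\{0\}$. It is then the zero scheme of a monic separable polynomial.

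\subsection{The family of curves}
Let $x$ and $\eta$ be the coordinates on $\PP^1_F\times\bbA^1_F$, and let $\cS$ be the blowup of this surface along $T\times\{0\}$. The map $\eta:\cS\to\bbA^1$ is flat and projective. Its fibers over $\eta\neq0$ are copies of $\PP^1$ with coordinate $x$.

The fiber $\Gamma$ over $0$ is a comb with handle $\PP^1_F$ and teeth $\PP^1\times T$. On the tooth over a geometric point $\theta$ of $T$ we use the coordinate $(x-\theta)/\eta$. The node is then at $\infty$. The strict transform $q_\theta$ of $\{x=\theta\}$ is a section of $\cS$ which meets this tooth at $0$. The section $q_0=\{x=0\}$ meets the handle away from the nodes.

Let $f_0:\Gamma\to X_F$ be constant with value $s$ on the handle, and equal to $\phi$ on the teeth.

\subsection{Deformations}
Consider the relative scheme of morphisms from the fibers of $\cS\to\bbA^1$ to $X_F$ which send $q_0$ to $s$. It has an $F$-point $y=[f_0]$. For a point $\theta$ of $T$ over an extension of $F$, write $\ev_\theta$ for evaluation at $q_\theta$. Thus $\ev_\theta(y)=\phi(0,\theta)$.

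\begin{proposition}\label{P:comb}
The point $y$ has an affine open neighborhood $Y$ such that:
\begin{enumerate}
\item $\eta:Y\to\bbA^1$ is smooth;
\item for every geometric point $\theta$ of $T$, the morphism $(\eta,\ev_\theta)$ from $Y_{\bar F}$ to $\bbA^1\times X_{\bar F}$ is smooth;
\item a point of $Y$ with $\eta\ne0$, over any extension of $F$, is a very free map $f:\PP^1\to X$ with $f(0)=s$ and $\ev_\theta(f)=f(\theta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Work over $\bar F$ and put $\cE=f_0^*T_X(-q_0-q_\theta)$. The restriction of $\cE$ to the handle is $\cO(-1)^n$. The kernel of the restriction map is a direct sum over the teeth. The tooth over $\theta$ contributes $\phi^*T_X(-2)$, and every other tooth contributes $\phi^*T_X(-1)$. Since $\phi^*T_X$ is ample, none of these bundles has an $H^1$. Hence $H^1(\Gamma,\cE)=0$.

By semicontinuity, the same vanishing holds for all $\theta$ on a neighborhood of $y$. The condition is Galois invariant, so the neighborhood can be taken affine and defined over $F$. This $H^1$ contains the obstructions to deforming a map along the base with prescribed values at $q_0$ and $q_\theta$ \cite[II.1.7]{Kollar-book}. This gives (2), and (1) follows. For $\eta\ne0$ the vanishing reads $H^1(\PP^1,f^*T_X(-2))=0$, which gives (3).
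\end{proof}

\section{Extension over a disc}\label{S:extension}

\subsection{Statement}
We return to Convention \ref{C:setup}.

\begin{proposition}\label{P:extend}
Let $t$ be a section near $K$, and let $s$ be a section over $V$. There is a section near $K\cup D$ which is $3\eps$-close to $t$ and has the same $m$-jet as $s$ at $p$.
\end{proposition}

We may assume that $K$ is nonempty. We perturb $t$ three times, in Sections \ref{SS:lift}, \ref{SS:curve} and \ref{SS:point}. Each perturbation is $\eps$-close to the section before it.

\subsection{Placing the section on a comb}\label{SS:lift}
By Lemma \ref{L:algebraic}, there is an algebraic section $t_0$ which is $\eps$-close to $t$. It is defined on a neighborhood $W$ of $K$ with finitely many components, so it factors through a finite reduced subscheme $Z_0\subset X$. Apply Section \ref{S:combs} with
\[
F=\cM(V),\qquad s\in X(F),\qquad Z=(Z_0)_F.
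\]
We obtain $T$, $\phi$, $Y$ and $y$.

Consider the monic polynomial defining $T$. The poles of its coefficients and the zeros of its discriminant form a discrete subset of $V$. Choose $r\in(1,3/2)$ such that $C_r$ avoids this subset. Let $U\subset V\cap W$ be the interior of a sector neighborhood of $C_r$ which also avoids it.

Each component $U_j$ of $U$ is simply connected. Therefore the polynomial has a full set of roots in $\cO(U_j)$, and $T_{\cM(U_j)}$ is a disjoint union of rational points. The restriction $t_0|_{U_j}$ is a rational point of $Z_{\cM(U_j)}$, and $T\to Z$ is surjective. Hence we can choose a root on each component so as to obtain a function $\theta\in\cO(U)$ with
\begin{equation}\label{E:oncomb}
\ev_\theta(y)=\phi(0,\theta)=t_0\qquad\text{on }U.
\end{equation}
Since $0\notin T$, the function $\theta$ is not identically zero on any component.

\subsection{Gluing a rational curve}\label{SS:curve}
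By Proposition \ref{P:comb}(1), the function $\eta$ is part of a system of local coordinates $x_1,\dots,x_d,\eta$ on $Y$ at $y$. Lemma \ref{L:spray} gives a spray $\sigma$ through $y$ over $V_0=\{|\zeta|<3/2\}$, with parameters $(u,w)\in\CC^d\times\CC$, such that
\[
x_i(\sigma)=hu_i,\qquad\eta(\sigma)=hw.
\]
By \eqref{E:oncomb}, the composite $\tau=\ev_\theta\circ\,\sigma$ is a spray through $t_0|_U$. The $u$-derivatives of $\sigma$ span the kernel of $d\eta$. So $\tau|_{w=0}$ is dominating, by Proposition \ref{P:comb}(2).

Apply Proposition \ref{P:glue} with $B_1=V_0$, taking for $w$ a small \emph{nonzero constant}. We obtain sets $A'$ and $B'$, a holomorphic map $u$ on $B'$, and a section $t_1$ over $A'$ which is $\eps$-close to $t_0$. Put
\[
f=\sigma(u,w)\in Y(\cM(B')).
\]
We have $\eta(f)=hw\neq0$ in the field $\cM(B')$. By Proposition \ref{P:comb}(3), $f$ is a very free map $\PP^1\to X$ over this field, and
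\begin{equation}\label{E:oncurve}
f(0)=s\quad\text{on }B',\qquad f(\theta)=t_1\quad\text{on }A'\cap B'.
\end{equation}

\subsection{Gluing a point of the curve}\label{SS:point}
Let $H$ be an affine neighborhood of $f$ in the scheme, over $\cM(B')$, of very free maps $\PP^1\to X$ which send $0$ to $s$. It is smooth, and evaluation at any point of $\PP^1$ other than $0$ is a smooth morphism on it.

The evaluation map $H\times\bbA^1\to X$ sends $(f,0)$ to $s$, and it is continuous on $\widehat\cM_p$-points. So there are a neighborhood $\cN$ of $f$ in $H(\widehat\cM_p)$ and an integer $M\geq0$ such that
\begin{equation}\label{E:jet}
j^m_p\bigl(f'(x)\bigr)=j^m_ps\qquad\text{for all }f'\in\cN,\ x\in\zeta^M\CC[[\zeta]].
\end{equation}

Choose an open disc $V_1$ with $B_r\subset V_1\Subset B'$. By Lemma \ref{L:spray} and Remark \ref{R:adic}, there is a dominating spray $\sigma'$ through $f\in H$ over $V_1$, all of whose specializations near $p$ lie in $\cN$. On $A'\cap V_1$ define
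\[
\tau'(u,w)=\sigma'(u)(\theta+w).
\]
By \eqref{E:oncurve} this is a spray through $t_1$. Since $\theta\neq0$, its restriction to $w=0$ is dominating.

Apply Proposition \ref{P:glue} to $t_1$ and $\tau'$, with $B_1=V_1$. It provides a sector neighborhood $L$, sets $A''$ and $B''$, and a number $\delta>0$. Approximating $\theta/\zeta^M$ on $L$ by a polynomial, we find
\[
\theta_1\in\zeta^M\CC[\zeta]\qquad\text{with}\qquad|\theta_1-\theta|<\delta\ \text{ on }L.
\]
Note that $\delta$ was fixed before $\theta_1$, so the size of $\theta_1$ outside $L$ plays no role. Take $w=\theta_1-\theta$. We obtain a holomorphic map $u$ on $B''$ and a section $t_2$ over $A''$, $\eps$-close to $t_1$, such that
\begin{equation}\label{E:match}
\sigma'(u)(\theta_1)=t_2\qquad\text{on }A''\cap B''.
\end{equation}

\subsection{End of proof}
The left hand side of \eqref{E:match} is a point of $X(\cM(B''))$, that is, a section over all of $B''$. It glues with $t_2$ to a section over $A''\cup B''$, which is a neighborhood of $K\cup D$. This section is $3\eps$-close to $t$. By \eqref{E:jet} it has the same $m$-jet as $s$ at $p$. Proposition \ref{P:extend} is proved.\qed

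\section{Global sections}\label{S:global}

\subsection{Setup}\label{SS:cover}
We now take the data of Theorem \ref{T:main}. Let $W$ be a neighborhood of $K$ on which $t$ is defined, small enough that $W\cap\Lambda=K\cap\Lambda$. By \ref{A:functions}(4), there is a smooth strictly subharmonic exhaustion function $\rho$ which is negative on $K$ and positive outside $W$. Put $K_0=\{\rho\le0\}\subset W$.

By \ref{A:rc}(2), each point $p\in\{\rho\ge0\}$ is the center of an arbitrarily small coordinate disc $V_p=\{|\zeta|<2\}$ carrying a section $s_p$. We can require that:
\begin{enumerate}
\item $V_p\cap K=\emptyset$ and $V_p\cap\Lambda\subset\{p\}$;
\item $|\rho-\rho(p)|<1$ on $V_p$;
\item $j^{m_p}_ps_p=j^{m_p}_pt_p$ if $p\in\Lambda$.
\end{enumerate}
For each integer $i\ge0$, cover the compact set $\{i\le\rho\le i+1\}$ by the interiors of finitely many of the discs $D_p=\{|\zeta|\le1\}$ centered in it. We obtain a sequence of discs $D_k\subset V_k$, $k\geq1$, with sections $s_k$. By (2), the family $(V_k)$ is locally finite.

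\subsection{Ordering the discs}\label{SS:order}
The numbers $\mu_k=\max_{D_k}\rho\geq0$ tend to infinity. We may therefore number the discs so that $\mu_1\le\mu_2\le\cdots$. Put
\[
K_k=K_0\cup D_1\cup\dots\cup D_k.
\]

\begin{lemma}\label{L:order}
The set $K_{k-1}$ contains none of the circles $\{|\zeta|=r\}\subset V_k$ with $1<r<2$.
\end{lemma}

\begin{proof}
We have $\rho\le\mu_k$ on $K_{k-1}$. The value $\mu_k$ is attained at an interior point of the disc $\{|\zeta|\le r\}$, and a strictly subharmonic function has no local maximum. Hence $\rho>\mu_k$ at some point of the boundary circle.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}\label{SS:limit}
We construct sections $t^{(k)}$ near $K_k$ which have the prescribed jets on $\Lambda\cap K_k$. Start with $t^{(0)}=t$.

Suppose that $t^{(k-1)}$ is given. By Lemma \ref{L:order}, we may apply Proposition \ref{P:extend} to $K_{k-1}$, $V_k$, $t^{(k-1)}$ and $s_k$. We take $\Lambda_0=\Lambda\cap(K_{k-1}\smallsetminus V_k)$, and $m$ at least as large as $m_\lambda$ for all $\lambda\in\Lambda\cap K_k$. This gives a section $t^{(k)}$ near $K_k$ with
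\[
\dist\bigl(t^{(k)},t^{(k-1)}\bigr)<2^{-k-1}\eps\qquad\text{on }K_{k-1}\smallsetminus V_k.
\]
It has the prescribed jets on $\Lambda_0$. The only other possible point of $\Lambda\cap K_k$ is the center of $V_k$, and there $t^{(k)}$ has the jet of $s_k$, which is the prescribed one.

Every compact subset of $S$ lies in $K_{k-1}\smallsetminus V_k$ for all large $k$. Hence the $t^{(k)}$ converge locally uniformly to a holomorphic map $x:S\to\PP^N(\CC)$. The equations of $X$ and the jet conditions pass to the limit, so $x$ is a point of $X(\cM)$ with the prescribed jets. Finally, $K\subset K_{k-1}\smallsetminus V_k$ for every $k$, so $\dist(x,t)<\eps$ on $K$.\qed

\subsection{Proof of Corollary \ref{C:C1}}\label{SS:C1}
Let $B$ be the affine space over $\cM$ which parametrizes systems of forms of degrees $d_1,\dots,d_l$. The universal zero locus in $B\times\PP^N$ is a vector bundle over $\PP^N$, and it is proper and dominant over $B$. Since $\sum d_i\le N$, its generic fiber is a smooth Fano complete intersection or a single point. It is therefore rationally connected.

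By \ref{A:rc}(3), the scheme $\{F_1=\dots=F_l=0\}$ contains a rationally connected closed subvariety defined over $\cM$. Theorem \ref{T:main}, applied to a projective resolution of this subvariety, gives an $\cM$-point. By \ref{A:functions}(1), its homogeneous coordinates can be chosen holomorphic and without common zeros.\qed

\subsection{Proof of Theorem \ref{T:real}}
Let $X\subset\PP^N$ be defined over $\cM^\iota$. Call a function or a section on an $\iota$-stable open set \emph{real} if $t(\iota z)=\overline{t(z)}$. The points of $X(\cM^\iota)$ are the real sections over $S$. We repeat the construction with $K=\Lambda=\emptyset$, keeping all sections real. Three changes are needed.

\subsubsection{The discs}
Start with a positive exhaustion function $\rho$, and replace it by $\rho+\rho\circ\iota$. Since $\iota$ has no fixed points, we can choose the discs so that $\overline V_k\cap\iota\overline V_k=\emptyset$. At step $k$ we add $D_k\cup\iota D_k$. Lemma \ref{L:order} still holds, because $\rho$ is invariant.

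It therefore suffices to prove Proposition \ref{P:extend} in the following form. If $K$ is $\iota$-stable and $t$ is real, then there is a real section near $K\cup D\cup\iota D$ which is close to $t$ on $K\smallsetminus(V\cup\iota V)$.

\subsubsection{The charts}
In Lemmas \ref{L:chart} and \ref{L:algebraic}, suppose first that two components of the domain of $t$ are exchanged by $\iota$. We then work on one of them and reflect.

On an $\iota$-stable component $W_i$ we run the proofs over $\cM(W_i)^\iota$, which is the fraction field of $\cO(W_i)^\iota$. We take $\xi$ defined over $\cM^\iota$, and we use $\iota$-stable subdomains and compact sets. Real homogeneous coordinates without common zeros exist: an invariant divisor has the form $E+\iota E$, so it is the divisor of a real function. Uniqueness in the implicit function theorem gives
\[
\beta(\iota z,\bar v)=\overline{\beta(z,v)}.
\]
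Thus real maps $v$ give real sections. In Lemma \ref{L:algebraic} we replace $b$ by $\frac12(b+\overline{b\circ\iota})$. As $a$ and $h$ are real, $v_i$ becomes real and stays small.

\subsubsection{The gluing}
Replace $A_r$ by $A_r\cap\iota A_r$. In the proof of Proposition \ref{P:glue}, choose $A_1$ and $\Omega$ to be $\iota$-stable, and apply Lemma \ref{L:cousin} to $A_1$ and $B_1\cup\iota B_1$. Extend a function $c$ on $C'\subset V$ to a real function on $C'\cup\iota C'$. Split it, and average each summand with its reflection. This gives bounded real-linear operators $a,b$ with $a(c)+b(c)=c$ on $C'$ and with $a(c)$ real.

The implicit function theorem applies to the underlying real Banach spaces. It yields a real $v$, and hence a real section $t'$. The comb and the two sprays of Section \ref{S:extension} are constructed over $V$ exactly as before. The final section is defined over $\iota B''$ by reflection, and it glues with $t_2$ there because $t_2$ is real.

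\medskip
The limit in Section \ref{SS:limit} is now a real section. The $C_1$ property follows by the argument of Section \ref{SS:C1}, applied over $\cM^\iota$.\qed

\appendix
\section{Quoted results}\label{A}

\subsection{Function theory}\label{A:functions}
Let $V$ be a connected non-compact Riemann surface. For (1)--(3) see \cite{BS} and \cite[Chapter 3]{Forster}.
\begin{enumerate}
\item Every divisor on $V$ is principal, and $\cM(V)$ is the fraction field of $\cO(V)$. Finite parts of the Laurent expansion of a meromorphic function can be prescribed on a discrete set. Holomorphic vector bundles on $V$ have no $H^1$, so surjections between them split.
\item A function holomorphic near a compact set $L\subset V$ is a uniform limit on $L$ of meromorphic functions on $V$ without poles on $L$.
\item Let $\Omega\Subset V$ be open. Integration against a Cauchy kernel for $V$ gives a linear solution operator for $\bar\partial$ on bounded smooth $(0,1)$-forms on $\Omega$. It is bounded for the supremum norms.
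\item Let $K\subset V$ be a compact Runge set with an open neighborhood $W$. There is a smooth strictly subharmonic exhaustion function which is negative on $K$ and positive outside $W$ \cite[Theorem 5.1.6]{Hormander}.
\end{enumerate}

\subsection{Rationally connected varieties}\label{A:rc}
All fields have characteristic zero. A map $f:\PP^1\to Y$ to a smooth variety is \emph{very free} if $f^*T_Y$ is ample.
\begin{enumerate}
\item Let $Y$ be smooth, projective and rationally connected over an algebraically closed field. For any $y_0,y_\infty\in Y$ there is a very free $f$ with $f(0)=y_0$ and $f(\infty)=y_\infty$ \cite[IV.3.9]{Kollar-book}. (If the two points coincide, compose a very free curve through the point with a double cover.) Smooth Fano varieties are rationally connected \cite[V.2.13]{Kollar-book}. These results are due to Koll\'ar, Miyaoka and Mori, and the last also to Campana.
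\item A smooth projective rationally connected variety over $\CC((\zeta))$ has a rational point. This follows from \cite{GHS}; see \cite[Th\'eor\`eme 7.5]{CT}. If the equations have convergent coefficients, every formal solution is approximated to any given order by a convergent one \cite{Artin}.
\item Let $g:Y\to B$ be a dominant proper morphism of varieties over a field $k$. Assume that $B$ is smooth and that the generic fiber is rationally connected. Then the fiber over any $k$-point of $B$ contains a rationally connected closed subvariety defined over $k$ \cite[Theorem 1.2]{HX}.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AF} A.~Alarc\'on and F.~Forstneri\v c, \emph{Oka-1 manifolds}, arXiv:2303.15855.

\bibitem{Artin} M.~Artin, \emph{On the solutions of analytic equations}, Invent. Math. \textbf{5} (1968), 277--291.

\bibitem{BS} H.~Behnke and K.~Stein, \emph{Entwicklung analytischer Funktionen auf Riemannschen Fl\"achen}, Math. Ann. \textbf{120} (1949), 430--461.

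\bibitem{Benoist} O.~Benoist, \emph{On the field of meromorphic functions on a Stein surface}, preprint.

\bibitem{BW} O.~Benoist and O.~Wittenberg, \emph{The tight approximation property}, J. Reine Angew. Math. \textbf{776} (2021), 151--200.

\bibitem{CW} F.~Campana and J.~Winkelmann, \emph{Dense entire curves in rationally connected manifolds}, with an appendix by J.~Koll\'ar, Algebr. Geom. \textbf{10} (2023).

\bibitem{CT} J.-L.~Colliot-Th\'el\`ene, \emph{Vari\'et\'es presque rationnelles, leurs points rationnels et leurs d\'eg\'en\'erescences}, in Arithmetic Geometry, Lecture Notes in Math. \textbf{2009}, Springer, 2011, 1--44.

\bibitem{Forster} O.~Forster, \emph{Lectures on Riemann Surfaces}, Graduate Texts in Math. \textbf{81}, Springer, 1981.

\bibitem{Forstneric} F.~Forstneri\v c, \emph{Stein Manifolds and Holomorphic Mappings}, second edition, Springer, 2017.

\bibitem{Gournay} A.~Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. \textbf{22} (2012), 311--351.

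\bibitem{GHS} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem{Gromov} M.~Gromov, \emph{Oka's principle for holomorphic sections of elliptic bundles}, J. Amer. Math. Soc. \textbf{2} (1989), 851--897.

\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV}, Publ. Math. IH\'ES \textbf{28} (1966) and \textbf{32} (1967).

\bibitem{Guralnick} R.~Guralnick, \emph{Matrices and representations over rings of analytic functions and other one-dimensional rings}, in Visiting Scholars' Lectures 1987, Texas Tech Univ. Math. Ser. \textbf{15}, 1988, 15--35.

\bibitem{HHK} D.~Harbater, J.~Hartmann and D.~Krashen, \emph{Applications of patching to quadratic forms and central simple algebras}, Invent. Math. \textbf{178} (2009), 231--263.

\bibitem{HT} B.~Hassett and Y.~Tschinkel, \emph{Weak approximation over function fields}, Invent. Math. \textbf{163} (2006), 171--190.

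\bibitem{HX} A.~Hogadi and C.~Xu, \emph{Degenerations of rationally connected varieties}, Trans. Amer. Math. Soc. \textbf{361} (2009), 3931--3949.

\bibitem{Hormander} L.~H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, third edition, North-Holland, 1990.

\bibitem{Kollar-book} J.~Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem{Kollar-local} J.~Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. \textbf{150} (1999), 357--367.

\bibitem{Lang} S.~Lang, \emph{On quasi algebraic closure}, Ann. of Math. \textbf{55} (1952), 373--390.

\bibitem{Lang-real} S.~Lang, \emph{The theory of real places}, Ann. of Math. \textbf{57} (1953), 378--391.

\end{thebibliography}

\end{document}
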